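\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{hypothesis}[lemma]{Hypothesis}
\numberwithin{equation}{section}

\newcommand\bbC{\mathbb C}
\newcommand\bbP{\mathbb P}
\newcommand\bbR{\mathbb R}
\newcommand\bbZ{\mathbb Z}
\newcommand\gm{\mathfrak m}
\newcommand\pa{\partial}
\newcommand\ddb{i\partial\overline{\partial}}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\RCD{\operatorname{RCD}}
\newcommand\tr{\operatorname{tr}}
\newcommand\vol{\operatorname{vol}}
\newcommand\dist{\operatorname{dist}}

\begin{document}
\title{Nowhere smooth limits of closed Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
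\maketitle

\begin{abstract}
We construct closed simply connected Einstein $7$-manifolds with $\Ric=6g$ that collapse to a five-dimensional space whose regular set is meagre. A collapsed limit of closed Einstein manifolds therefore need not be a Riemannian manifold on any open set, in contrast with the non-collapsed case. At a residual set of points of our limit, the tangent cone is not even unique. The same phenomena occur in every dimension at least $9$. The manifolds are links of Calabi--Yau deformations of toric hyperk\"ahler cones. A two-torus acting on them shrinks to a point while its circles with fixed points keep a definite length, and these circles leave a singular trace along a dense family of flats.
\end{abstract}

\tableofcontents

\section{Introduction}

A Riemannian manifold $(M,g)$ is Einstein if its Ricci tensor is a constant multiple of $g$. By Gromov's precompactness theorem, a sequence of closed Einstein $n$-manifolds with bounded Einstein constants and diameters subconverges, with its normalized volume measures, to a compact metric measure space $\Sigma$. By work of Cheeger--Colding \cite{CC} and Colding--Naber \cite{CoN}, there is an integer $k\le n$, the essential dimension of $\Sigma$, such that $\bbR^k$ is the only tangent cone at almost every point. Such points are called regular and the others singular. The sequence is said to collapse if $k<n$.

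Without collapse, the Einstein equation has a strong regularizing effect. The regular set is open and dense, and it is a smooth Einstein manifold \cite{Anderson,CC}. Its complement has codimension at least four \cite{ChN}.

In the collapsed case, a smooth open dense subset is known to exist under additional assumptions. This is so when the sectional curvature is bounded \cite{Fukaya}, and in dimension four when the Euler characteristic is bounded \cite{CT}. It is also the case for K3 surfaces \cite{GW,SZ} and for Calabi--Yau metrics collapsing along a holomorphic fibration \cite{Tosatti,STZ}. These results raise the following question: is every limit of closed Einstein manifolds a Riemannian manifold on an open dense set? We refer to \cite{Naber} for a survey of the regularity problems for limit spaces.

Much is known about what can go wrong for more flexible classes of metrics. Under a lower Ricci bound alone, the Hausdorff dimension of a limit can be fractional \cite{PW}, and a limit can have no manifold point \cite{HNW}. Tangent cones need not be unique \cite{CC}, and neither need asymptotic cones, even for K\"ahler metrics \cite{DZ}. These constructions perturb the metric in ways that the Einstein equation forbids. Among non-compact Ricci-flat manifolds, the Gibbons--Hawking ansatz with infinitely many centres \cite{AKL} gives irregular limits, and Hattori \cite{Hattori} used it to obtain non-unique asymptotic cones. That construction rests on superposing positive harmonic functions on $\bbR^3$, and it does not produce closed manifolds. To our knowledge, the question above has remained open for closed Einstein manifolds, as has the uniqueness of tangent cones of their limits.

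The purpose of this article is to answer both questions in the negative (see Theorem~\ref{lim.3} below for a more precise statement).

\begin{theorem}\label{int.1}
There is a sequence of closed simply connected Sasaki--Einstein $7$-manifolds $(M_i,g_i)$, with $\Ric(g_i)=6g_i$, converging to a space $\Sigma$ of essential dimension $5$ whose regular set is meagre. In particular, no nonempty open subset of $\Sigma$ is locally isometric to a Riemannian manifold, even one whose metric is only continuous.
\end{theorem}

Thus the regular set has full measure, while the singular set is generic in the sense of Baire. The proof also says what happens at a generic point.

\begin{corollary}\label{int.2}
At every point of a residual subset of $\Sigma$, one tangent cone is $\bbR^5$ and another one is not.
\end{corollary}

It follows that the curvature of the sequence blows up everywhere.

\begin{corollary}\label{int.3}
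For any $\rho>0$ and any points $p_i\in M_i$, the infimum of the sectional curvature of $g_i$ on $B_\rho(p_i)$ tends to $-\infty$.
\end{corollary}

Taking products gives examples in higher dimensions.

\begin{corollary}\label{int.4}
For each $n\ge 9$, there is a convergent sequence of closed simply connected $n$-manifolds with $\Ric=6g$ whose limit has non-unique tangent cones on a residual set.
\end{corollary}

The mechanism comes from Rochon's study of Taub--NUT deformations of toric hyperk\"ahler manifolds \cite[Corollary~1.4 and \S4]{Rochon}. There, keeping one irrational direction of a torus at bounded size makes the whole torus disappear from the tangent cone at infinity, and the geometry is read off from the moment map. We use the same effect at a finite scale. A torus $\bbR^2/2\pi\Lambda$ shrinks to a point when the lattice $\Lambda$ becomes dense. Yet any number of primitive vectors of $\Lambda$ can converge to prescribed nonzero vectors of $\bbR^2$. The circles they generate keep a definite length. If such a circle has fixed points, their image under the moment map is a flat of codimension three that remains visible in the limit.

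For the toric hyperk\"ahler cones over the $7$-manifolds of Boyer--Galicki--Mann--Rees \cite{BGMR}, these flats cannot be dense. We therefore move them in a way that destroys the hyperk\"ahler structure but keeps the Calabi--Yau one. Small Sasaki--Einstein deformations of these manifolds were found by van Coevering \cite{vC}. We need large ones, which we obtain by adapting an argument of S\"u\ss{} \cite{Suss}. The metrics are then no longer explicit, and the main work is to prove estimates that depend neither on the lattice nor on the number of flats.

Our examples say nothing about tangent cones of non-collapsed limits. We also do not know whether the conclusion of Theorem~\ref{int.1} can occur in dimensions $4$, $5$, $6$ or $8$, on a fixed manifold, or for closed Ricci-flat manifolds.

Section~\ref{sec.flat} studies harmonic maps on regions of a limit space that are almost Euclidean at all small scales. Section~\ref{sec.cone} constructs the Einstein manifolds, and Section~\ref{sec.est} proves the uniform estimates. In Section~\ref{sec.lim}, we show that these estimates rule out almost Euclidean regions, and we deduce the results stated above.

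\section{Almost Euclidean regions of limit spaces}\label{sec.flat}

In this section, we show that a harmonic chart on an almost Euclidean region cannot concentrate much measure on small balls. It is convenient to work with $\RCD(K,N)$ spaces. This class is compact under pointed measured Gromov--Hausdorff convergence, once the measures are normalized. It contains the complete $N$-manifolds with $\Ric\ge K$, and the metric cone over a closed $7$-manifold with $\Ric\ge 6$ is $\RCD(0,8)$ \cite{Ketterer}. We will use the following facts.

\begin{enumerate}
\item[(R1)] An $\RCD(K,N)$ space has an essential dimension $k$: at almost every point, its blow-ups converge to $\bbR^k$ with a multiple of the Lebesgue measure \cite{BS}. The essential dimension is lower semicontinuous under convergence \cite{Kitabeppu}.
\item[(R2)] The quotient of an $\RCD(K,N)$ space by a compact Lie group of measure preserving isometries is $\RCD(K,N)$ \cite{GKMS}.
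\item[(R3)] Along a convergent sequence of spaces, harmonic functions on balls with bounded $L^2$ norms subconverge to a harmonic function, locally uniformly and strongly in $H^{1,2}_{\mathrm{loc}}$ \cite{Jiang,AH}.
\item[(R4)] If an $\RCD(0,N)$ space is isometric to $\bbR^k$, its measure is a multiple of the Lebesgue measure. This follows from the splitting theorem \cite{Gigli}.
\end{enumerate}

\begin{definition}
For a point $y$ of a proper length space, let $\theta_k(y,\rho)$ be $\rho^{-1}$ times the pointed Gromov--Hausdorff distance between $\overline{B}_\rho(y)$ and the closed ball of radius $\rho$ in $\bbR^k$. This is a continuous function of $y$.
\end{definition}

For a harmonic function $f$ on a ball $B_\rho(y)$ of an $\RCD$ space $(Y,\gm)$, set
$$
N_y(f,\rho)=\Big(\frac1{\gm(B_\rho(y))}\int_{B_\rho(y)}|f-f(y)|^2\,d\gm\Big)^{1/2}.
$$
We say that $f$ is \textbf{slow} at $(y,\rho)$ if $N_y(f,\rho)\le 2^{11/10}N_y(f,\rho/2)<\infty$. The next two statements follow the three circles argument of Ding \cite{Ding}. They are variants of the transformation theorems of Cheeger--Jiang--Naber \cite{CJN} and Huang--Huang \cite{HH}, and we prove them in the form that we need.

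\begin{lemma}\label{flat.2}
There are constants $\delta,\lambda,c_0\in(0,\frac14)$ such that the following holds whenever $(Y,\gm)$ is $\RCD(0,8)$ and $\theta_6(y,\rho/\sqrt\delta)\le\delta$.
\begin{enumerate}
\item $\gm(B_{\rho/2}(y))\le 2^{-59/10}\gm(B_\rho(y))$.
\item A function that is slow at $(y,\rho)$ is slow at $(y,\rho/2)$.
\item Let $F$ be a six-dimensional vector space of functions that are slow at $(y,\rho)$, on which $N_y(\cdot,\rho/2)$ is a norm. If $\lambda\rho/2\le\dist(y,y')\le\lambda\rho$, then some nonzero $f\in F$ satisfies $|f(y')-f(y)|\ge c_0N_y(f,\rho/2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\rho=1$ and that all functions vanish at $y$. Consider first a harmonic function $f$ on the unit ball of $\bbR^6$ with $f(0)=0$. Its expansion in homogeneous polynomials gives
$$
N_0(f,\rho)^2=\sum_{n\ge1}c_n\rho^{2n},\qquad c_n\ge0.
$$
If $f$ is slow at $(0,1)$, then $\sum_{n\ge 1} c_n\le4^{1/10}c_1+4^{-9/10}\sum_{n\ge2}c_n$. Hence $N_0(f,1)\le C|\nabla f(0)|$, and so $|\nabla^2f|\le C|\nabla f(0)|$ on $B_{1/2}$. By Taylor's formula, we can fix $\lambda$ and $c_0$ so that
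\begin{equation}\label{flat.3}
|f(y')|\ge2c_0N_0(f,1/2)
\end{equation}
whenever $f$ is slow at $(0,1)$, $\lambda/2\le|y'|\le\lambda$, and $\nabla f(0)$ is parallel to $y'$.

Suppose now that one of the assertions fails along a sequence with $\delta\to0$. By (R4), the spaces converge to $\bbR^6$ with the Lebesgue measure, so it cannot be (1).

If it is (2), normalize the offending functions by $N_y(f,1/2)=1$. By (R3), they subconverge to a harmonic function with
$$
N_0(f,1)\le2^{11/10},\qquad N_0(f,1/2)=1,\qquad N_0(f,1/4)\le2^{-11/10}.
$$
The Cauchy--Schwarz inequality gives $N_0(f,1/2)^2\le N_0(f,1)N_0(f,1/4)$, with equality only for homogeneous $f$. So $f$ is homogeneous of degree $11/10$, which is impossible.

If it is (3), take bases of the spaces $F$ that are orthonormal for $N_y(\cdot,1/2)$. They subconverge to an orthonormal basis of a six-dimensional space of slow functions on the unit ball of $\bbR^6$. On this space, $f\mapsto\nabla f(0)$ is injective, hence onto $\bbR^6$. Some nonzero element thus has gradient parallel to the limit of the points $y'$. It satisfies \eqref{flat.3}, so its approximations satisfy the conclusion of (3), a contradiction.
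\end{proof}

From now on, $\delta$ denotes the constant of Lemma~\ref{flat.2}.

\begin{proposition}\label{flat.4}
Let $U$ be an open subset of an $\RCD(0,8)$ space such that $\theta_6(y,\rho)\le\delta$ for all $y\in U$ and $\rho\le\rho_0$. Let $\nu:U\to\bbR^6$ be harmonic. Suppose that, along some sequence of blow-ups at $y_0\in U$, the space converges to $\bbR^6$ and the rescalings of $\nu-\nu(y_0)$ converge to an invertible linear map. Then there are a closed ball $D\subset U$ centred at $y_0$ and a constant $C$ such that
\begin{equation}\label{flat.5}
\dist(y,y')^{11/10}\le C|\nu(y)-\nu(y')|\qquad\text{for } y,y'\in D,
\end{equation}
and
\begin{equation}\label{flat.6}
\gm\{y\in D: |\nu(y)-x|\le\rho\}\le C\rho^{59/11}\qquad\text{for } x\in\bbR^6,\ \rho>0.
\end{equation}
\end{proposition}

\begin{proof}
A linear function satisfies $N(f,\rho)=2N(f,\rho/2)$ about every point. We can therefore choose $\rho_1\le\sqrt\delta\rho_0$ with $B_{3\rho_1}(y_0)\subset U$, and $c_1>0$, with the following property. For all $y\in B_{\rho_1}(y_0)$ and all unit vectors $a\in\bbR^6$, the function $a\cdot\nu$ is slow at $(y,\rho_1)$ and $N_y(a\cdot\nu,\rho_1/2)\ge c_1$.

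Let $\rho=2^{-n}\rho_1$. By Lemma~\ref{flat.2}(2) and induction on $n$, the function $a\cdot\nu$ is slow at $(y,\rho)$ and
$$
N_y(a\cdot\nu,\rho/2)\ge c_1(\rho/\rho_1)^{11/10}.
$$
Let $D$ have radius $\lambda\rho_1/2$. Given distinct $y,y'\in D$, choose $n$ with $\lambda\rho/2\le\dist(y,y')\le\lambda\rho$. Lemma~\ref{flat.2}(3), applied to $F=\{a\cdot\nu: a\in\bbR^6\}$, gives \eqref{flat.5}.

By Lemma~\ref{flat.2}(1), we have $\gm(B_\rho(y)\cap D)\le C\rho^{59/10}$ for $y\in D$. By \eqref{flat.5}, the set in \eqref{flat.6} has diameter at most $C\rho^{10/11}$. This proves \eqref{flat.6}.
\end{proof}

What will matter is that $59/11>5$.

\section{Calabi--Yau deformations of toric hyperk\"ahler cones}\label{sec.cone}

In this section, we construct the Einstein manifolds. Identify $\bbR^2$ with its dual, let $\Lambda\subset\bbR^2$ be a lattice, and set $T=\bbR^2/2\pi\Lambda$. Primitive, pairwise non-parallel vectors $u_1,\dots,u_d$ generating $\Lambda$ define a toric hyperk\"ahler cone of dimension $8$ with smooth link \cite{BGMR}, \cite[Theorem~4.1]{BD}. Its moment map takes values $(t,z)\in\bbR^2\times\bbC^2$, and the circle generated by $u_j$ is fixed over the flat $\{\langle t,u_j\rangle=0,\ \langle z,u_j\rangle=0\}$. All these flats lie in the four-dimensional set where $t$, $\operatorname{Re}z$ and $\operatorname{Im}z$ are collinear. To fill out $\bbR^6$, we replace $\langle z,u_j\rangle$ by an unrelated linear form $\ell_j(z)$ and consider the flats
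\begin{equation}\label{cone.1}
\Pi_j=\{(t,z)\in\bbR^2\times\bbC^2:\ \langle t,u_j\rangle=0,\ \ell_j(z)=0\}.
\end{equation}

Let $\Gamma$ be the group of the eight signed permutation matrices of size two. It acts irreducibly on $\bbR^2$ and on $\bbC^2$, and it acts on linear forms by $\gamma\ell=\ell\circ\gamma^{-1}$.

\begin{hypothesis}\label{cone.2}
We have $\Lambda=q^{-1}\bbZ^2$ for a positive integer $q$, and:
\begin{enumerate}
\item the vectors $u_1,\dots,u_d$ are primitive in $\Lambda$, are pairwise non-parallel, and generate $\Lambda$;
\item the linear forms $\ell_1,\dots,\ell_d$ on $\bbC^2$ are nonzero and pairwise non-proportional;
\item the set $\{\pm(u_j,\ell_j)\}$ is $\Gamma$-invariant;
\item $1\le\sum_j|u_j|\le2$.
\end{enumerate}
\end{hypothesis}

Let $w^m$, for $m$ in the dual lattice $\Lambda^*$, be the characters of the complex torus $T^{\bbC}$. Write $a_+=\max(a,0)$ and set
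$$
\chi_m=w^m\prod_j\ell_j^{\langle m,u_j\rangle_+},\qquad R=\bigoplus_{m\in\Lambda^*}\bbC[z_1,z_2]\,\chi_m .
$$
This is a ring, because
\begin{equation}\label{cone.3}
\chi_m\chi_{m'}=\chi_{m+m'}\prod_j\ell_j^{\frac12(|\langle m,u_j\rangle|+|\langle m',u_j\rangle|-|\langle m+m',u_j\rangle|)}.
\end{equation}
We call the lines $u_j^\perp$ \textbf{walls}, and the components of the complement of their union \textbf{chambers}. If $m$ and $m'$ lie in the closure of one chamber, then $\chi_m\chi_{m'}=\chi_{m+m'}$. So $R$ is finitely generated. Let $X=\operatorname{Spec}R$.

The torus $T^\bbC$ acts on $X$, fixing $z$ and giving $\chi_m$ the weight $m$. By \eqref{cone.3}, there is also a $\bbC^*$-action, written $p\mapsto\lambda\cdot p$, for which $z$ has weight $2$ and $\chi_m$ has weight
$$
\|m\|=\sum_j|\langle m,u_j\rangle| .
$$
Let $o$ be its unique fixed point. Let $L\subset\bbC^2$ be the union of the lines $\{\ell_j=0\}$, and let $X^\circ=\{z\notin L\}\cong(\bbC^2\setminus L)\times T^\bbC$. Given a basis $m_1,m_2$ of $\Lambda^*$, the form
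$$
\Omega=dz_1\wedge dz_2\wedge d\log w^{m_1}\wedge d\log w^{m_2}
$$
on $X^\circ$ is independent of the basis up to sign. It is $T^\bbC$-invariant and has weight $4$ under $\bbC^*$.

\begin{lemma}\label{cone.4}
The variety $X\setminus\{o\}$ is smooth and simply connected, and $\Omega$ extends to a nowhere vanishing holomorphic $4$-form on it.
\end{lemma}

\begin{proof}
Fix $m_0\in\Lambda^*\setminus\{0\}$. Let $I_+$ and $I_0$ be the sets of indices $j$ for which $\langle m_0,u_j\rangle$ is positive and zero, respectively. Then $I_0$ has at most one element. Set
\begin{equation}\label{cone.5}
\widetilde w^m=w^m\prod_{j\in I_+}\ell_j^{\langle m,u_j\rangle}.
\end{equation}
Replacing $w$ by $\widetilde w$ does not change $\Omega$. We have $\chi_{m_0}=\widetilde w^{m_0}$, and computing $\chi_{m+nm_0}$ for large $n$ shows that
$$
R[\chi_{m_0}^{-1}]=\bigoplus_m\bbC[z_1,z_2]\,\widetilde w^m\prod_{j\in I_0}\ell_j^{\langle m,u_j\rangle_+}.
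$$
If $I_0$ is empty, the open set $\{\chi_{m_0}\ne0\}$ is thus $\bbC^2\times T^\bbC$, with coordinates $(z,\widetilde w)$.

If $I_0=\{j\}$, use the primitivity of $u_j$ to choose a basis with $\langle m_1,u_j\rangle=1$ and $\langle m_2,u_j\rangle=0$. The open set is then $\{xy=\ell_j(z)\}\times\bbC^*$, where $x=\ell_j\widetilde w^{m_1}$, $y=\widetilde w^{-m_1}$, and $\widetilde w^{m_2}$ is the coordinate on $\bbC^*$. If $\ell'$ is a linear form independent of $\ell_j$, then $\Omega$ is a nonzero constant times $dx\wedge dy\wedge d\ell'\wedge d\log\widetilde w^{m_2}$. In both cases the open set is smooth and $\Omega$ has no zero or pole.

At a point outside all these open sets, $\prod_j\ell_j^{|\langle m,u_j\rangle|}=\chi_m\chi_{-m}$ vanishes for every $m\neq0$. So some $\ell_j$ vanishes. Taking $m$ on the wall $u_j^\perp$ shows that a second form vanishes too. Hence $z=0$ and the point is $o$.

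Finally, $X\setminus\{o\}$ contains $\bbC^2\times T^\bbC$ as a Zariski open subset, so its fundamental group is a quotient of $\pi_1(T)=\Lambda$. The circle generated by $u_j$ fixes $\{x=y=0\}$, so its orbits are null-homotopic. Since the $u_j$ generate $\Lambda$, the fundamental group is trivial.
\end{proof}

The variety $X$ has further symmetries. By \eqref{cone.3}, there is an involution $\iota$ that fixes $z$ and exchanges $\chi_m$ with $\chi_{-m}$. Next, let $\gamma\in\Gamma$, and write $\gamma(u_j,\ell_j)=\epsilon_j(u_{j'},\ell_{j'})$ with $\epsilon_j=\pm1$. The assignment
$$
f(z)\mapsto f(\gamma^{-1}z),\qquad \chi_m\mapsto\Big(\prod_j\epsilon_j^{\langle m,u_j\rangle_+}\Big)\chi_{\gamma m}
$$
respects \eqref{cone.3}, so it is an automorphism of $R$. These automorphisms, together with $\iota$ and $T$, generate a finite extension $G$ of $T$. The compact group $G$ commutes with $\bbC^*$ and preserves $\Omega\wedge\overline\Omega$.

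We will apply the following criterion of Demailly and Koll\'ar \cite[Theorem~6.4]{DK}. Let $S$ be a Fano orbifold of dimension $n$, and let $G$ be a compact group of automorphisms of $S$. Suppose that for every $G$-invariant singular metric $h_0e^{-\varphi}$ on $K_S^{-1}$ with semipositive curvature, $h_0$ being smooth, the function $e^{-\alpha\varphi}$ is integrable for some $\alpha\in(\frac n{n+1},1)$. Then $S$ has a $G$-invariant K\"ahler--Einstein metric. Our verification of this condition follows the idea of \cite{Suss}: the involution $\iota$ reduces it to a statement on $\bbP^1$.

\begin{theorem}\label{cone.6}
Under Hypothesis~\ref{cone.2}, there is a smooth $G$-invariant function $r>0$ on $X\setminus\{o\}$ with $r(\lambda\cdot p)=|\lambda|r(p)$ such that $\omega=\ddb(r^2/2)$ is a K\"ahler cone metric and $\omega^4$ is a constant multiple of $\Omega\wedge\overline\Omega$. In particular, $M=\{r=1\}$ is a closed simply connected Sasaki--Einstein $7$-manifold with $\Ric=6g$.
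\end{theorem}

\begin{proof}
Let $S=(X\setminus\{o\})/\bbC^*$. Suppose that $\lambda\in\bbC^*$ fixes a divisor pointwise. Since $\{z=0\}$ has codimension two, $\lambda^2=1$. Then $\lambda$ preserves $\Omega$, so it is not a reflection, and it acts trivially. Hence $S$ is a three-dimensional orbifold without branch divisor.

Since $\Omega$ has weight $4$, the sections of $K_S^{-1}$ are the functions of weight $4$, and $S$ is Fano. Singular metrics on $K_S^{-1}$ with semipositive curvature correspond to plurisubharmonic functions $\psi\not\equiv-\infty$ on $X\setminus\{o\}$ with
$$
\psi(\lambda\cdot p)=\psi(p)+4\log|\lambda|^2.
$$
We claim that if $\psi$ is $G$-invariant, then $e^{-\alpha\psi}$ is locally integrable on $X\setminus\{o\}$ for every $\alpha\in(0,1)$.

On $X^\circ$, define $\sigma\in\bbR^2$ by
\begin{equation}\label{cone.7}
\log|\chi_m|^2=\langle m,\sigma\rangle+\tfrac12\sum_j|\langle m,u_j\rangle|\log|\ell_j|^2 .
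\end{equation}
Since $\psi$ is $T$-invariant, it is a function of $(\sigma,z)$ that is convex in $\sigma$. It is even in $\sigma$ because of $\iota$. Therefore
$$
\psi(\sigma,z)\ge\psi_0(z):=\psi(0,z).
$$
Convexity also shows that $\psi_0\not\equiv-\infty$. The locus $\sigma=0$ contains the local holomorphic sections $w^m=\prod_j\ell_j^{-\langle m,u_j\rangle/2}$, so $\psi_0$ is plurisubharmonic on $\bbC^2\setminus L$. By \eqref{cone.7}, it is locally bounded above near $L\setminus\{0\}$. It therefore extends to a plurisubharmonic function on $\bbC^2$.

This function is $\Gamma$-invariant and satisfies $\psi_0(\lambda z)=\psi_0(z)+2\log|\lambda|^2$. So $\frac1{2\pi}\ddb\psi_0$ defines a $\Gamma$-invariant measure of mass $2$ on $\bbP^1$. As $\Gamma$ has no fixed point on $\bbP^1$, every atom has mass at most $1$. Hence $e^{-\alpha\psi_0}$ is locally integrable on $\bbC^2\setminus\{0\}$ for all $\alpha<1$. Being homogeneous of degree $-4\alpha>-4$, it is also integrable near the origin.

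On a compact subset $K$ of $X\setminus\{o\}$, formula \eqref{cone.7} gives $|\sigma|\le C(1+\sum_j|\log|\ell_j||)$. The push-forward by $z$ of the measure $\Omega\wedge\overline\Omega$ on $K$ thus has a compactly supported density that lies in every $L^p$ with $p<\infty$. The claim now follows from H\"older's inequality.

The criterion gives a $G$-invariant K\"ahler--Einstein metric on $S$. If $\psi$ corresponds to the induced metric on $K_S^{-1}$, then $r=e^{\psi/8}$ has the stated properties. This is the usual correspondence between K\"ahler--Einstein orbifolds and Calabi--Yau cones \cite[Chapter~11]{BG}.
\end{proof}

We may multiply $r$ by a constant, which does not change the isometry class of $M$. We do so to arrange that
\begin{equation}\label{cone.8}
\max_M|z|=1 .
\end{equation}

\section{Uniform estimates for the moment map}\label{sec.est}

In this section, we keep Hypothesis~\ref{cone.2} and the metric of Theorem~\ref{cone.6}. Unless stated otherwise, $c$ and $C$ denote positive \emph{universal} constants. In particular, they do not depend on $q$, on $d$, or on the position of the flats. The only geometric bounds we use are $\Ric=6g$ on $M$ and its consequence $\operatorname{diam}M\le\pi$.

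Let $\Phi=r^2/2$, and let $\gm$ be the Riemannian measure of $X$, normalized so that $\gm\{r\le1\}=1$. For $e\in\bbR^2$, let $\phi^e_\tau$ be the flow that fixes $z$ and multiplies $\chi_m$ by $\exp(\tau\langle m,e\rangle/2)$. The moment map $t:X\to\bbR^2$ of $T$ is given by
$$
\langle t,e\rangle=\frac{d}{d\tau}\Big|_{\tau=0}\Phi\circ\phi^e_\tau .
$$
Up to sign, the Killing field $K_e$ generated by $e$ is the complex structure applied to $\nabla\langle t,e\rangle$. Since $\phi^e_\tau$ preserves $\Omega$, the function $\langle t,e\rangle$ is harmonic. The six real components of
$$
\nu=(t,z):X\to\bbR^2\times\bbC^2=\bbR^6
$$
are therefore harmonic and homogeneous of degree two.

\begin{lemma}\label{est.1}
We have $\frac14\le\max_M|t|\le1$, and $|d\nu|\le C$ on $\{0<r\le2\}$. Every linear combination $f$ of $t_1,t_2$, or of $z_1,z_2$, with coefficient vector of norm one satisfies $\max_M|df|\ge c$. The $T$-orbits in $M$ have diameter at most $C/q$.
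\end{lemma}

\begin{proof}
Let $\eta=\sum_j\pm u_j$, for any choice of signs. For the flow $p\mapsto e^{\tau/2}\cdot\phi^{-\eta}_\tau(p)$, the weights of $z$ and $\chi_m$ are nonnegative, because $\|m\|\ge\langle m,\eta\rangle$. Along an orbit, $\Phi$ is convex in $\tau$ and bounded as $\tau\to-\infty$, so it is nondecreasing. This gives $\langle t,\eta\rangle\le\Phi$, and hence $\sum_j|\langle t,u_j\rangle|\le\Phi$. By $\Gamma$-invariance, the quadratic form $\sum_j\langle\cdot,u_j\rangle^2/|u_j|$ is scalar. Thus
$$
\Phi\ge\sum_j\frac{\langle t,u_j\rangle^2}{|t|\,|u_j|}=\frac{|t|}2\sum_j|u_j|\ge\frac{|t|}{2},
$$
and $|t|\le1$ on $M$.

Now take $m_0$ in a chamber and let $\eta=\sum_j\operatorname{sign}\langle m_0,u_j\rangle\,u_j$. The function $\widetilde w^m$ of \eqref{cone.5} has weight $\langle m,\eta\rangle$ under $\bbC^*$. The above flow therefore fixes the points of $\{\chi_{m_0}\ne0\}$ where $z=0$. At such a point of $M$, we get $\langle t,\eta\rangle=\frac12$, so $|t|\ge\frac14$.

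The bound on $d\nu$ follows from \eqref{cone.8}, homogeneity and the Cheng--Yau gradient estimate. It gives $|K_e|\le C|e|$ on $M$, and hence the bound on the orbits. Finally, the images $t(M)$ and $z(M)$ are $\Gamma$-invariant. By irreducibility, the average of $|\langle\gamma x,e\rangle|^2$ over $\gamma\in\Gamma$ is $\frac12|x|^2|e|^2$. So $\max_M|f|\ge c$, and $|df|\ge|\pa_rf|=2|f|$ on $M$.
\end{proof}

We next describe the metric in the coordinates $(t,z)$. This is the generalized Gibbons--Hawking ansatz of Pedersen--Poon \cite{PP}; see also \cite[Chapter~1]{Li}.

On $X^\circ$, define $s\in\bbR^2$ by $\langle m,s\rangle=\log|w^m|^2$, so that $\Phi=\Phi(s,z)$ and $t=\pa_s\Phi$. By homogeneity, for $m\neq0$ we have
\begin{equation}\label{est.2}
\Phi\ge b_m|\chi_m|^{2/\|m\|},
\end{equation}
where $b_m>0$ is not claimed to be universal. For $z\notin L$, the strictly convex function $\Phi(\cdot,z)$ thus grows exponentially in all directions, and $s\mapsto t$ is a diffeomorphism of $\bbR^2$. It follows that
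\begin{equation}\label{est.3}
\nu:X^\circ\to\bbR^2\times(\bbC^2\setminus L)\quad\text{is a principal $T$-bundle.}
\end{equation}
Consider the Legendre transform and its two Hessians,
$$
\Psi(t,z)=\min_s\big(\Phi(s,z)-\langle t,s\rangle\big),\qquad V=-(\Psi_{t_at_b}),\qquad W=(\Psi_{z_k\overline z_l}).
$$
Then $V$ is the inverse of $\pa_s^2\Phi$, and $W$ is the Schur complement of $\pa_s^2\Phi$ in the complex Hessian of $\Phi$. Completing the square gives
$$
\omega=\sum_{a,b}V_{ab}\,i\pa t_a\wedge\overline\pa t_b+\sum_{k,l}W_{k\overline l}\,i\,dz_k\wedge d\overline z_l .
$$
So $dt$ is orthogonal to $dz$, and their Gram matrices are $V^{-1}$ and $W^{-1}$, up to universal factors and transposition. Set
$$
J_t=|dt_1\wedge dt_2|^2,\qquad J_z=|dz_1\wedge dz_2|^2 .
$$
These are universal multiples of $1/\det V$ and $1/\det W$. The Gram determinant of the six real components of $\nu$ is a universal multiple of $J_tJ_z^2$.

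The Monge--Amp\`ere equation says that $\det W/\det V$ is constant. Moreover, the push-forward $\nu_*\gm$ has a density $h$ with respect to the Lebesgue measure, of the form
\begin{equation}\label{est.4}
h=a_1\det V=a_2\det W
\end{equation}
with constants $a_1,a_2>0$ that depend on the data.

\begin{lemma}\label{est.5}
For every open ball $B\subset\bbR^6$, the set $\nu^{-1}(B)$ is connected.
\end{lemma}

\begin{proof}
The set $B\setminus(\bbR^2\times L)$ is connected. By \eqref{est.3}, so is its preimage, and this preimage is dense in the open set $\nu^{-1}(B)$.
\end{proof}

We must now exclude that $\nu$ degenerates as the data vary. The tool is the following propagation of smallness.

\begin{lemma}\label{est.6}
Let $\xi\not\equiv0$ be a holomorphic tensor field on $X\setminus\{o\}$ such that $|\xi|$ is homogeneous of degree $1$ or $2$. Then
$$
\frac1{\vol M}\int_M\log\frac{\max_M|\xi|}{|\xi|}\le C .
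$$
\end{lemma}

\begin{proof}
Since the metric is K\"ahler and Ricci-flat, $\log|\xi|$ is subharmonic by the Bochner formula. As $\Delta\log r=6r^{-2}$, we get $\Delta_M\log|\xi|\ge-12$ in the sense of distributions. The Green function of $M$ with mean zero is bounded below by $-C/\vol M$, because $\Ric\ge0$ and $\operatorname{diam}M\le\pi$ \cite[\S3]{BM}. Green's formula at a maximum point of $|\xi|$ gives the result.
\end{proof}

\begin{proposition}\label{est.7}
We have
\begin{equation}\label{est.8}
\frac1{\vol M}\int_M\big(|\log J_t|+|\log J_z|\big)\le C,
\end{equation}
and
\begin{equation}\label{est.9}
\tr V+\tr W\le Ch\qquad\text{on }\nu(X^\circ\cap\{r\le2\}).
\end{equation}
\end{proposition}

\begin{proof}
Let $f=(f_1,f_2)$ be either $t$ or $z$, and let $\kappa=\max_M|df_1\wedge df_2|$. By Lemma~\ref{est.1}, $\kappa\le C$. We claim that $\kappa\ge c$.

Let $p\in M$ be a maximum point of $|f|$. After an orthogonal or unitary change of basis, we have $f_2(p)=0$ and $|f_1(p)|\ge\frac14$. Then $|f_1|\ge\frac18$ on a ball $B$ of $M$ centred at $p$, of universal radius. Contracting $df_1\wedge df_2$ with $\pa_r$ and using homogeneity gives
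$$
|f_1\,df_2-f_2\,df_1|\le C\kappa\qquad\text{on } M.
$$
Hence $|d(f_2/f_1)|\le C\kappa$ on $B$, and so $|f_2|\le C\kappa$ on $B$. Since $f_2$ is homogeneous and harmonic, the gradient estimate gives $|df_2|\le C\kappa$ on the concentric ball of half the radius. By Bishop--Gromov, that ball has volume at least $c\vol M$.

Now $|df_2|$ is a constant multiple of the norm of a holomorphic tensor. This tensor is $df_2$ itself if $f=z$, and the $(1,0)$-part of a Killing field $K_e$ if $f=t$. Also $\max_M|df_2|\ge c$ by Lemma~\ref{est.1}. Lemma~\ref{est.6} therefore gives $\log(c/\kappa)\le C$, which proves the claim.

The maxima of $J_t$ and $J_z$ on $M$ thus lie between $c$ and $C$. Lemma~\ref{est.6} with $\xi=dz_1\wedge dz_2$ bounds the average of $|\log J_z|$. Since $J_t/J_z$ is constant, \eqref{est.8} follows.

By \eqref{est.8}, Jensen's inequality and homogeneity, $\int_{\{r\le1\}}J_t\,d\gm\ge c$. By \eqref{est.3} and \eqref{est.4}, this integral is a universal multiple of $a_1$ times the Lebesgue measure of $\nu(X^\circ\cap\{r\le1\})$. That set is contained in a ball of universal radius, so $a_1\ge c$. In the same way, $a_2\ge c$.

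Finally, Lemma~\ref{est.1} shows that the eigenvalues of $V$ and $W$ are at least $c$ where $r\le2$. For matrices of size two, this implies $\tr V\le C\det V$ and $\tr W\le C\det W$. Together with \eqref{est.4}, this gives \eqref{est.9}.
\end{proof}

We can now prove the main estimate. It shows that the density $h$ blows up along the flat $\Pi_j$ at least like $|u_j|$ divided by the distance to $\Pi_j$, in an averaged sense, however small the torus is.

\begin{theorem}\label{est.10}
Let $x\in\Pi_j$ and $\rho>0$, and suppose that $\nu^{-1}(B_\rho(x))\subset\{r\le2\}$. Then
$$
\gm\big(\nu^{-1}(B_\rho(x))\big)\ge c\,|u_j|\,\rho^5 .
$$
\end{theorem}

\begin{proof}
Set
$$
\widetilde\Psi(t,z)=\Psi(t,z)-\sum_k\langle t,u_k\rangle_+\log|\ell_k(z)|^2 .
$$
We first check that $\widetilde\Psi$ is locally bounded on $\bbR^6$, and that it extends smoothly across $L$ when $t$ lies in a chamber.

Fix a chamber and a point $m_0\in\Lambda^*$ in it. On the chart $\{\chi_{m_0}\ne0\}=\bbC^2\times T^\bbC$, define $\widetilde s$ by $\langle m,\widetilde s\rangle=\log|\widetilde w^m|^2$. For $t$ in the closed chamber, \eqref{cone.5} gives
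$$
\widetilde\Psi(t,z)=\min_{\widetilde s}\big(\Phi(\widetilde s,z)-\langle t,\widetilde s\rangle\big).
$$
Taking $\widetilde s=0$ gives a local upper bound. For the lower bound, let $m_1,m_2\in\Lambda^*$ span the two edges of the chamber. Write $t=\alpha_1m_1+\alpha_2m_2$ with $\alpha_1,\alpha_2\ge0$, and put $y_a=\langle m_a,\widetilde s\rangle$. Since $\chi_{m_a}=\widetilde w^{m_a}$, inequality \eqref{est.2} gives
$$
\Phi(\widetilde s,z)-\langle t,\widetilde s\rangle\ge\sum_{a=1}^2\Big(\tfrac12b_{m_a}e^{y_a/\|m_a\|}-\alpha_ay_a\Big).
$$
The right side is bounded below, locally uniformly in $t$. If $\alpha_1,\alpha_2>0$, it tends to infinity with $\widetilde s$. The minimum is then attained for every $z\in\bbC^2$, and it depends smoothly on $(t,z)$ by strict convexity.

Write $\Delta_t=\sum_a\pa_{t_a}^2$ and $\Delta_z=\sum_l\pa_{z_l}\pa_{\overline z_l}$. By \eqref{est.9}, the functions $\tr V$ and $\tr W$ are integrable on $B_\rho(x)$. For $t$ off the walls, $\widetilde\Psi(t,\cdot)$ is smooth and $\Delta_z\widetilde\Psi=\tr W$. For $z\notin L$, the function $\Psi(\cdot,z)$ is smooth and $\Delta_t\Psi=-\tr V$. Fubini's theorem therefore gives, as distributions on $B_\rho(x)$,
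$$
\Delta_z\widetilde\Psi=\tr W,\qquad
\Delta_t\widetilde\Psi=-\tr V-\sum_k|u_k|\,\log|\ell_k|^2\;\mathcal H^5\big|_{u_k^\perp\times\bbC^2},
$$
where $\mathcal H^n$ denotes Hausdorff measure. Now $\Delta_z\log|\ell_k|^2$ is $\pi$ times the area measure of the line $\{\ell_k=0\}$. Since $\Delta_t$ and $\Delta_z$ commute, every $\beta\in C^\infty_c(B_\rho(x))$ satisfies
$$
\pi\sum_k|u_k|\int_{\Pi_k}\beta\,d\mathcal H^3=-\int\big(\tr W\,\Delta_t\beta+\tr V\,\Delta_z\beta\big).
$$
Choose $\beta\ge0$ with $\beta=1$ on $B_{\rho/2}(x)$ and $|\nabla^2\beta|\le C\rho^{-2}$. The left side is at least $c|u_j|\rho^3$. By \eqref{est.9}, the right side is at most $C\rho^{-2}\int_{B_\rho(x)}h$, and the theorem follows.
\end{proof}

\section{Collapse along a dense family of flats}\label{sec.lim}

In this last section, we choose the data and pass to the limit. Fix nonzero vectors $v_n\in\bbR^2$ and nonzero linear forms $l_n$ on $\bbC^2$, for $n\ge1$, with the following properties.

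\begin{enumerate}
\item The $\Gamma$-orbits of the points $[v_n]\in\bbR\bbP^1$ have four elements each and are pairwise disjoint. The same holds for the points $[l_n]\in\bbC\bbP^1$.
\item The pairs $([v_n],[l_n])$ are dense in $\bbR\bbP^1\times\bbC\bbP^1$.
\item $4\sum_n|v_n|=\frac32$.
\end{enumerate}
Such a choice exists, since condition (1) excludes only finitely many directions at each step. Every point of $\bbR^2\times\bbC^2$ satisfies $\langle t,v\rangle=0$ and $l(z)=0$ for some nonzero $v$ and $l$. By (2), the union of the flats
$$
P_n=\{\langle t,v_n\rangle=0,\ l_n(z)=0\}
$$
is therefore dense in $\bbR^6$.

\begin{lemma}\label{lim.1}
For all large $i$, there are integers $q_i\ge i$ and vectors $v_{n,i}\in q_i^{-1}\bbZ^2$, $1\le n\le i$, with $|v_{n,i}-v_n|\le2^{-i}|v_n|$ and with the following property. Representatives modulo sign of the pairs $\gamma(v_{n,i},l_n)$, for $\gamma\in\Gamma$ and $n\le i$, satisfy Hypothesis~\ref{cone.2}.
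\end{lemma}

\begin{proof}
Both coordinates of $v_n$ are nonzero, by (1). By the prime number theorem, for large $q$ we can approximate $v_n$ as closely as we wish by $(a,b)/q$, where $|b|$ is an odd prime and $a$ is even. Replacing $a$ by $a+2$ if necessary, we may assume that $b$ does not divide $a$. Then $(a,b)$ is primitive. The subgroup generated by its $\Gamma$-orbit contains $2\bbZ^2$ and surjects onto $(\bbZ/2)^2$, so it is $\bbZ^2$. The remaining conditions follow from (1) and (3) once $i$ is large and the approximations are close enough.
\end{proof}

Let $X_i$, $M_i$, $\gm_i$, $\nu_i$ and $T_i$ be the objects associated with these data in Sections~\ref{sec.cone} and~\ref{sec.est}. Pass to a subsequence along which $M_i$ converges to a space $\Sigma$. Then $(X_i,\gm_i)$ converges to the metric cone $(Y,\gm)$ over $\Sigma$, which is $\RCD(0,8)$. By Lemma~\ref{est.1} and (R3), we may also assume that $\nu_i$ converges to a locally Lipschitz map $\nu:Y\to\bbR^6$ that is harmonic away from the vertex.

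\begin{proposition}\label{lim.2}
The space $\Sigma$ has essential dimension $5$. At almost every point $y\in Y$, there is a sequence of blow-ups along which $Y$ converges to $\bbR^6$ and the rescalings of $\nu-\nu(y)$ converge to an invertible linear map.
\end{proposition}

\begin{proof}
Let $k$ be the essential dimension of $\Sigma$, so that $Y$ has essential dimension $k+1$. By Lemma~\ref{est.1}, the diameters of the $T_i$-orbits in $M_i$ tend to zero. So $\Sigma$ is also the limit of the quotients $M_i/T_i$, which have essential dimension $5$. By (R1) and (R2), $k\le5$.

Let $\mathcal G_i$ and $\mathcal G$ be the Gram matrices of the gradients of the components of $\nu_i$ and $\nu$. By \eqref{est.8} and homogeneity, on any fixed annulus about the vertex,
$$
\gm_i\{\det\mathcal G_i<\varepsilon\}\le C/|\log\varepsilon|\qquad\text{for }0<\varepsilon<1,
$$
with $C$ independent of $i$. The matrices $\mathcal G_i$ are uniformly bounded there, and they converge strongly to $\mathcal G$ by (R3). Hence $\det\mathcal G>0$ almost everywhere.

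Almost every $y$ is thus a regular point and a Lebesgue point of $\mathcal G$ with $\det\mathcal G(y)>0$. At such a point, (R3) shows that the rescalings of $\nu-\nu(y)$ subconverge to a harmonic map $\bbR^{k+1}\to\bbR^6$. This map is Lipschitz, hence linear, and its Gram matrix is $\mathcal G(y)$. It therefore has rank six. So $k=5$ and the map is invertible.
\end{proof}

We can now state the main result.

\begin{theorem}\label{lim.3}
There is $\delta'>0$ such that the set of points $p\in\Sigma$ satisfying
$$
\liminf_{\rho\to0}\theta_5(p,\rho)=0\qquad\text{and}\qquad\limsup_{\rho\to0}\theta_5(p,\rho)\ge\delta'
$$
is residual in $\Sigma$.
\end{theorem}

\begin{proof}
The first condition defines a $G_\delta$ set. This set contains the regular points, so it is dense. A point that violates the second condition lies in one of the closed sets
$$
E_N=\{p\in\Sigma:\ \theta_5(p,\rho)\le\delta'\text{ for all }\rho\le1/N\}.
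$$
It is therefore enough to show that each $E_N$ has empty interior.

Suppose that $E_N$ contains a nonempty open set $U'$. At small scales near $r=1$, the cone $Y$ is asymptotically isometric to the product of a line with a rescaling of $\Sigma$. If $\delta'$ is small enough in terms of $\delta$, the set $U=(\frac9{10},\frac{11}{10})\times U'\subset Y$ thus satisfies $\theta_6(y,\rho)\le\delta$ for all $y\in U$ and all $\rho$ below some $\rho_0>0$. Choose $y_0\in U$ as in Proposition~\ref{lim.2}. Proposition~\ref{flat.4} gives a closed ball $D\subset U$, centred at $y_0$ and of some radius $\rho_2\le\frac12$, on which \eqref{flat.5} and \eqref{flat.6} hold.

By \eqref{flat.5}, there is $\rho_3>0$ such that $|\nu(y)-\nu(y_0)|\ge3\rho_3$ whenever $\dist(y,y_0)=\rho_2$. Let $B=B_{2\rho_3}(\nu(y_0))\subset\bbR^6$, and choose $y_i\in X_i$ converging to $y_0$. For large $i$, the set $\nu_i^{-1}(B)$ contains $y_i$ and does not meet the sphere of radius $\rho_2$ about $y_i$. It is connected by Lemma~\ref{est.5}. Hence
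\begin{equation}\label{lim.4}
\nu_i^{-1}(B)\subset B_{\rho_2}(y_i)\subset\{r\le2\}.
\end{equation}

By density, there are an index $n$ and a point $x\in P_n$ with $|x-\nu(y_0)|<\rho_3$. Since $v_{n,i}\to v_n$, we can choose points $x_i\to x$ with $x_i$ on the flat of $X_i$ associated with $(v_{n,i},l_n)$. Fix $\rho<\rho_3$. For large $i$ we have $B_\rho(x_i)\subset B$, so Theorem~\ref{est.10} applies by \eqref{lim.4} and gives
$$
\gm_i\big(\nu_i^{-1}(B_\rho(x_i))\big)\ge c\,|v_{n,i}|\,\rho^5 .
$$
By \eqref{lim.4} again, every limit of points of these sets lies in the compact set $\{y\in D:|\nu(y)-x|\le\rho\}$. Letting $i\to\infty$ and using \eqref{flat.6}, we obtain
$$
c\,|v_n|\,\rho^5\le\gm\{y\in D:|\nu(y)-x|\le\rho\}\le C\rho^{59/11},
$$
with $C$ independent of $\rho$. Since $v_n\ne0$ and $59/11>5$, this is false for small $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{int.1} and Corollary~\ref{int.2}]
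The manifolds $M_i$ are given by Theorem~\ref{cone.6}, and $\Sigma$ has essential dimension $5$ by Proposition~\ref{lim.2}. Let $p$ belong to the residual set of Theorem~\ref{lim.3}. Choose $\rho_n\to0$ with $\theta_5(p,\rho_n)\le n^{-2}$. The blow-ups at the scales $\rho_n/n$ converge to $\bbR^5$. The second condition of Theorem~\ref{lim.3} gives another tangent cone at $p$, whose unit ball is not isometric to that of $\bbR^5$. This proves Corollary~\ref{int.2} and shows that the regular set is meagre.

A residual set meets every nonempty open set, while a manifold with a continuous Riemannian metric has a unique tangent cone at each point. This gives the last assertion of Theorem~\ref{int.1}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{int.3}]
Otherwise, along a subsequence, the points $p_i$ converge to some $p\in\Sigma$ and the sectional curvature is uniformly bounded below on $B_\rho(p_i)$. Triangle comparison then passes to the limit near $p$. So $\Sigma$ has curvature bounded below in the sense of Alexandrov near $p$, and its tangent cones are unique there \cite{BGP}. This contradicts Corollary~\ref{int.2}.
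\end{proof}

\begin{proof}[Proof of Corollary~\ref{int.4}]
Give $S^{n-7}$ the round metric with $\Ric=6g$. The manifolds $M_i\times S^{n-7}$ are Einstein and simply connected, and they converge to $\Sigma\times S^{n-7}$. The tangent cones at $(p,p')$ are the products $Z\times\bbR^{n-7}$, where $Z$ is a tangent cone of $\Sigma$ at $p$. Such a product is isometric to $\bbR^{n-2}$ only if $Z$ is isometric to $\bbR^5$. The result now follows from Corollary~\ref{int.2}.
\end{proof}

\end{document}
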